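\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Bl}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\df}{\mathsf d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{\bf Blow-up for the complex Ginzburg--Landau equation\\ on and beyond the critical curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

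\begin{document}
\maketitle

\begin{abstract}
We determine, in every dimension, the critical and supercritical parameters for which the complex Ginzburg--Landau equation has a blow-up solution with the usual quadratic profile. They form an explicit open part of the critical curve, which depends on the dimension. For these parameters the profile is stable, its scale and phase are universal, and it is reached by all large data with a single nondegenerate peak. Just beyond this part of the curve, we construct stable self-similar blow-up solutions. Finally, we show that single point blow-up, with a flat profile, occurs for all values of the parameters. The proofs reduce the problem to an ordinary differential equation for the Hessian at the maximum point.
\end{abstract}

\section{Introduction}

This paper is concerned with the complex Ginzburg--Landau equation
\begin{equation}\label{CGL}
u_t=(1+i\beta)\Delta u+(1+i\delta)|u|^{p-1}u+\alpha u,\qquad u(\cdot,0)=u_0\in L^\infty(\R^N,\C),
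\end{equation}
where $p>1$, $N\ge1$ and $\alpha,\beta,\delta\in\R$. It is the standard amplitude equation near an oscillatory instability; see \cite{AK} for the physical background. The Cauchy problem is locally well posed in $L^\infty$. If the maximal time $T$ is finite, then $\|u(t)\|_{L^\infty}\to\infty$ and we say that $u$ blows up. A point $a$ is a blow-up point if $u$ is unbounded in every neighborhood of $(a,T)$.

\begin{definition}
Set
\begin{gather*}
m=\frac1{p-1},\qquad q=m(1+i\delta),\qquad D=1+\delta^2,\qquad k=m\big(p-\delta^2-(p+1)\beta\delta\big),\\
\gamma=m(p\beta+\delta),\qquad \Gamma_N=4\gamma^2+N\beta(3\gamma-\beta).
\end{gather*}
The pair $(\beta,\delta)$ is \emph{subcritical}, \emph{critical} or \emph{supercritical} according as $k>0$, $k=0$ or $k<0$. Let $\rho_N\in(0,1]$ be the positive root of $N\rho(3+\rho)=4$, and put
\[
\delta_N=\sqrt{\frac{p\,(p-1+p\rho_N)}{p-1-\rho_N}}\quad\text{if }p>1+\rho_N,\qquad \delta_N=+\infty\quad\text{otherwise}.
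\]
\end{definition}

\begin{definition}\label{def:quad}
A solution \emph{has the quadratic profile} if $T<\infty$ and there are $\theta_*(t)\in\R$, $x_*(t)\in\R^N$ and positive symmetric matrices $\ell(t)$ with bounded condition number such that
\[
\sup_{z\in\R^N}\Big|e^{-i\theta_*(t)}(T-t)^{m}u\big(x_*(t)+\ell(t)z,t\big)-(p-1+|z|^2)^{-q}\Big|\to0\quad\text{as }t\to T.
\]
Nothing is assumed about the size or the regularity of $\theta_*$, $x_*$ and $\ell$.
\end{definition}

For the heat equation ($\beta=\delta=0$), such solutions were constructed by Bricmont and Kupiainen \cite{BK} and by Merle and Zaag \cite{MeZ}. In the subcritical case they were predicted by Hocking and Stewartson \cite{HS} and constructed by Zaag \cite{Z} and by Masmoudi and Zaag \cite{MZ}. Chen, Hou, Nguyen and Wang \cite{CHNW} obtained subcritical existence and stability in all dimensions. In these results $\ell^2\approx(T-t)|\log(T-t)|$.

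In the critical case, Popp, Stiller, Kuznetsov and Kramer \cite{PSKK} formally found the law $\ell^2\approx(T-t)|\log(T-t)|^{1/2}$ for $p=3$, $N=1$ and $\delta^2<15$. Nouaili and Zaag \cite{NZ} constructed such a solution for $\beta=0$. The closest work to ours is that of Duong, Nouaili and Zaag \cite{DNZ}. They construct a stable solution with this law for $\beta\ne0$ and $0<\delta<\delta_1$, and give the proof for $N=1$; their threshold $p_{cri}$ is our $\delta_1$. The case $|\delta|\ge\delta_1$ is not treated there.

Less is known in the supercritical case. The same authors \cite{DNZflat} constructed flat blow-up solutions, presumably unstable, for $N=1$ and $\beta=0$. They raised the case $\beta\neq0$, and the existence of blow-up for general parameters, as open questions. For $\beta=\delta$, blow-up follows from an energy argument \cite{CDW}. Self-similar solutions close to those of the Schr\"odinger equation were studied in \cite{PS}, and Dahne and Figueras \cite{DF} proved their existence, with computer assistance, for a purely imaginary nonlinear coefficient. That case is not of the form \eqref{CGL}.

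\subsection{Statement of the results}

Our first result completes the list of parameters for which the quadratic profile occurs.

\begin{theorem}[The exact range]\label{th1}
Let $k\le0$. Equation \eqref{CGL} has a solution with the quadratic profile if and only if $k=0$ and $|\delta|<\delta_N$.
\end{theorem}

\begin{theorem}[Blow-up profile and stability]\label{th2}
Let $k=0$ and $|\delta|<\delta_N$. Then $\Gamma_N>0$. Put
\[
b=\frac{p-1}{4\sqrt{D\Gamma_N}},\qquad \nu=-\frac{4N\beta D\,b}{(p-1)^2},
\]
and let $\cO\subset L^\infty$ be the set of data whose solution has the quadratic profile. There is $\mu=\mu(p,\beta,\delta,N)\in\R$ such that the following holds.

\textup{(i)} If $u_0\in\cO$, then $u$ blows up at exactly one point $a$. For some $\theta_0\in\R$, with $S=|\log(T-t)|$, we have as $t\to T$
\begin{equation}\label{profile}
\bigg\|(T-t)^{q}e^{-i(\theta_0+\nu\sqrt S+\mu\log S)}u(\cdot,t)-\Big(p-1+\frac{b\,|\cdot-a|^2}{(T-t)\sqrt S}\Big)^{-q}\bigg\|_{L^\infty}\le\frac{C\log S}{\sqrt S}.
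\end{equation}

\textup{(ii)} Moreover $u(t)\to u^*$ in $C^2_{loc}(\R^N\setminus\{a\})$, and with $S_x=2\big|\log|x-a|\big|$,
\[
u^*(x)\sim e^{i(\theta_0+\nu\sqrt{S_x}+\mu\log S_x)}\Big(\frac{b|x-a|^2}{\sqrt{S_x}}\Big)^{-q}\quad\text{as }x\to a.
\]

\textup{(iii)} The set $\cO$ is open in $L^\infty$, and $T$ and $a$ are continuous on $\cO$.

\textup{(iv)} Let $u_0$ be bounded, uniformly continuous, and smooth near a point $x_0$. Assume that $\sup_{|x-x_0|\ge r}|u_0(x)|<|u_0(x_0)|$ for all $r>0$ and that the Hessian of $|u_0|$ at $x_0$ is negative definite. Then $\Lambda u_0\in\cO$ for all large $\Lambda$.
\end{theorem}

\begin{rem}
For $N=1$, $b$ is the constant $b_{cri}$ of \cite{DNZ}, and \eqref{profile} improves the error $S^{-1/4}$ obtained there. For $N\ge2$ and $\beta\neq0$ the constant $b$ is different, and the range may shrink. For example, if $p=3$ then $\delta_1^2=15$, $\delta_2^2\approx7.7$ and $\delta_3^2\approx5.9$. So the one-dimensional statement does not carry over unchanged to higher dimensions.
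\end{rem}

The quadratic profile disappears when the critical curve is crossed, but stable blow-up persists.

\begin{theorem}[Stable self-similar blow-up in the supercritical case]\label{th3}
Let $(\beta_0,\delta_0)$ be critical with $|\delta_0|<\delta_N$. For every supercritical $(\beta,\delta)$ close enough to $(\beta_0,\delta_0)$, there are $\Omega\in\R$ and a radial function $Q$ such that $(T-t)^{-q-i\Omega}Q(x/\sqrt{T-t})$ solves \eqref{CGL} with $\alpha=0$, and
\[
\big\|Q-(p-1+b_*|y|^2)^{-q}\big\|_{L^\infty}+|\Omega|\le C|k|,\qquad b_*=\frac{(p-1)|k|}{2D\Gamma_N}.
\]
For each $\alpha\in\R$ there is an open subset of $L^\infty$, meeting $C_c^\infty$, of data whose solution blows up at exactly one point $a$ and satisfies, for some $\theta_0\in\R$,
\[
(T-t)^{q+i\Omega}\,u\big(a+y\sqrt{T-t},t\big)\to e^{i\theta_0}Q(y)\quad\text{locally uniformly as }t\to T.
\]
\end{theorem}

Our last result covers all parameters, in particular the rest of the critical curve.

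\begin{theorem}[Blow-up for all parameters]\label{th4}
For all $p>1$, $N\ge1$ and $\alpha,\beta,\delta\in\R$, there are $b_0>0$ and a radial $u_0\in C_c^\infty$ whose solution blows up in finite time $T$, only at the origin, with
\[
\Big\|(T-t)^qu(\cdot,t)-\Big(p-1+\frac{b_0|\cdot|^4}{T-t}\Big)^{-q}\Big\|_{L^\infty}\to0\quad\text{as }t\to T.
\]
\end{theorem}

\begin{rem}
We do not claim that the solutions of Theorem \ref{th4} are stable. We also do not decide whether some other profile is stable when $k=0$ and $|\delta|\ge\delta_N$, or far inside the supercritical region. Collapse beyond the critical curve is discussed formally for $p=3$ in \cite{HS,PSKK}, and we claim no priority for the heuristic picture.
\end{rem}

We now describe the method. Following \cite{CHNW}, we use amplitude and phase variables and normalize the solution by its value and its Hessian at the maximum point. Following the renormalization idea of \cite{BK}, we advance by long steps in similarity time. During each step the diffusion is small, and we only prove that the normalized solution stays bounded in $C^K$. No accurate approximate solution is needed. Indeed, this bound forces the Taylor coefficients at the maximum point to be functions of the Hessian, up to negligible errors, and the Hessian then solves an explicit ODE. The $C^K$ bound follows from closeness to the profile in $L^\infty$ alone, which is why the method also proves nonexistence.

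The paper is organized as follows. Section \ref{s2} derives the ODE, and Section \ref{s3} defines the set in which solutions are trapped. Section \ref{s4} proves existence, and Section \ref{s5} treats single point blow-up and the final profile. Section \ref{s6} completes the proofs of Theorems \ref{th1} and \ref{th2}. Section \ref{s7} proves Theorems \ref{th3} and \ref{th4}. The computation at the endpoint $|\delta|=\delta_N$ is in the Appendix.

\section{Formal approach}\label{s2}

This section is purely algebraic; its relation to actual solutions is established in Proposition \ref{red}. From now on we divide $u$ by $m^m$. The nonlinearity becomes $F(u)=q|u|^{p-1}u$ and, up to a dilation and a constant phase, the quadratic profile becomes
\[
G(z)=(1+|z|^2)^{-q}.
\]

Where $u\neq0$, the solution is smooth for $t>0$ and we write $u=v^{-q}e^{im\psi}$ with $v=|u|^{1-p}$ and $\psi$ real. The equation for $\log u$ gives
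\begin{equation}\label{vpsi}
v_t=-1-(p-1)\alpha v+\cA(v,\psi),\qquad \psi_t=-(p-1)\alpha\delta+\cB(v,\psi),
\end{equation}
where, with $a_\pm=1\pm\beta\delta$ and $h=\gamma-\beta=m(\beta+\delta)$,
\begin{align*}
\cA&=a_-\Delta v-k\frac{|\nabla v|^2}v+\beta v\Delta\psi-2h\nabla v\cdot\nabla\psi+mv|\nabla\psi|^2,\\
\cB&=-\beta D\frac{\Delta v}v+D\gamma\frac{|\nabla v|^2}{v^2}+a_+\Delta\psi-2mD\frac{\nabla v\cdot\nabla\psi}v-m(\beta-\delta)|\nabla\psi|^2 .
\end{align*}

Let $x(t)$ be a nondegenerate minimum point of $v(\cdot,t)$. Define $s$, $\theta$, $y$, $W$, $V$ and $\Psi$ by
\[
u(x(t),t)=e^{qs+i\theta},\qquad y=e^{s/2}(x-x(t)),\qquad W(y,s)=\frac{u(x,t)}{u(x(t),t)}=V^{-q}e^{im\Psi},\qquad\Psi(0,s)=0.
\]
Put $\omega=-\frac d{dt}e^{-s}$ and $\xi=e^{s/2}\frac{d}{ds}x(t)$. A prime denotes $d/ds$. The Taylor expansions at $y=0$ read
\[
V=1+By\cdot y+\sum_{j\ge3}V_j,\qquad \Psi=\sum_{j\ge1}\Psi_j,\qquad B=\tfrac12\nabla^2v(x(t),t),
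\]
with $V_j,\Psi_j$ homogeneous of degree $j$. Let $[\cA]_j$ and $[\cB]_j$ be the homogeneous parts of $\cA(V,\Psi)$ and $\cB(V,\Psi)$. For $\alpha=0$, \eqref{vpsi} gives
\begin{equation}\label{jets}
\begin{gathered}
\omega=1-[\cA]_0,\qquad 2B\xi\cdot y=-\omega^{-1}[\cA]_1,\qquad \theta'=m\big(\omega^{-1}[\cB]_0+\xi\cdot\nabla\Psi_1\big),\\
B'y\cdot y=\omega^{-1}[\cA]_2+\xi\cdot\nabla V_3,\\
V_j'=(1-\tfrac j2)V_j+\omega^{-1}[\cA]_j+\xi\cdot\nabla V_{j+1},\qquad \Psi_j'=-\tfrac j2\Psi_j+\omega^{-1}[\cB]_j+\xi\cdot\nabla\Psi_{j+1}.
\end{gathered}
\end{equation}
Let $Y_j$ stand for $V_j$ ($j\ge3$) or $\Psi_j$ ($j\ge1$). The last two lines have the form
\begin{equation}\label{sys}
B'=\cF(B,Y),\qquad Y_j'=-r_jY_j+\cG_j(B,Y),\qquad r_j\ge\tfrac12 .
\end{equation}
Here $\cF$ involves only the $Y_i$ with $i\le4$, and $\cG_j$ only those with $i\le j+2$. Each term of $\cA$ and $\cB$ contains two derivatives, so we have the following scaling property.

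\medskip\noindent\textbf{(H)} \emph{Put $B=\eps\hat B$ and $Y_j=\eps^{j/2}\hat Y_j$. For $\hat B$ in a compact set of positive matrices, $\hat Y$ bounded and $\eps$ small, the quantities $\eps^{-1}(\omega-1)$, $\eps^{-1/2}\xi$, $\eps^{-1}\theta'$, $\eps^{-2}\cF$ and $\eps^{-1-j/2}\cG_j$ are smooth functions of $(\eps,\hat B,\hat Y)$.}

\medskip
If $\alpha\ne0$, additional terms of size $O(|\alpha|e^{-s})$ appear in $\omega$, $\theta'$, $\eps^{-1}B'$ and $\eps^{-j/2}Y_j'$, and a smaller one appears in $\xi$.

If the $Y_j$ of odd degree vanish, so do $\xi$ and the $\cG_j$ of odd degree. In that case $\cF$, $\cG_j$ and $\theta'$ are analytic near $(B,Y)=0$. Set $\bar Y_j=0$ for $j$ odd. For $j$ even, let $\bar Y_j(B)$ be the sum of two homogeneous polynomials in $B$, of degrees $\frac j2+1$ and $\frac j2+2$, such that
\begin{equation}\label{res}
\mathcal R_j(B):=-r_j\bar Y_j+\cG_j(B,\bar Y)-\partial_B\bar Y_j\,\cF(B,\bar Y)=O(|B|^{j/2+3}).
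\end{equation}
By (H), this determines first the terms of degree $\frac j2+1$ and then those of degree $\frac j2+2$. The result is equivariant under $O(N)$. The reduced vector field is the analytic map $\bar\cF(B)=\cF(B,\bar Y(B))$.

\begin{lemma}\label{alg}
\textup{(i)} We have
\[
\bar\cF(B)=-4kB^2-8D\big(4\gamma^2B^3+\beta(3\gamma-\beta)(\tr B)B^2\big)+O(|k||B|^3+|B|^4).
\]
\textup{(ii)} If $k=0$, then $\gamma\ne0$ and $\Gamma_N$ has the sign of $\delta_N-|\delta|$.

\noindent\textup{(iii)} Let $c_*\lambda^4I$ be the quartic term of $\bar\cF(\lambda I)$. If $k=\Gamma_N=0$, then $c_*>0$.
\end{lemma}

\begin{proof}
(i) Put $P_j=B^jy\cdot y$ and $t_j=\tr B^j$. The terms of lowest degree in $\bar Y$ are
\[
\bar\Psi_2=2\beta Dt_1P_1+4D\gamma P_2,\qquad \bar\Psi_4=-\beta Dt_1P_1^2-4D\gamma P_1P_2,\qquad \bar V_4=4kP_1P_2 .
\]
Up to the stated error,
\[
\bar\cF(B)y\cdot y=-4kP_2+\beta(\Delta\bar\Psi_4+P_1\Delta\bar\Psi_2)-2h\nabla P_1\cdot\nabla\bar\Psi_2.
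\]
Since $\Delta(P_iP_j)=2t_iP_j+2t_jP_i+8P_{i+j}$, we find
\[
\Delta\bar\Psi_4+P_1\Delta\bar\Psi_2=-8D\big((\beta+\gamma)t_1P_2+4\gamma P_3\big),\qquad \nabla P_1\cdot\nabla\bar\Psi_2=8D(\beta t_1P_2+2\gamma P_3).
\]
As $h=\gamma-\beta$, (i) follows.

(ii) If $k=0$, then $\delta\neq0$ and
\[
\beta=\frac{p-\delta^2}{(p+1)\delta},\qquad\gamma=\frac{m(p^2+\delta^2)}{(p+1)\delta},\qquad r:=\frac\beta\gamma=\frac{(p-1)(p-\delta^2)}{p^2+\delta^2}<1 .
\]
Thus $\Gamma_N=N\gamma^2(r+\rho_N)(3+\rho_N-r)$ has the sign of $r+\rho_N$. This is the sign of $p(p-1+p\rho_N)-\delta^2(p-1-\rho_N)$.

Part (iii) is proved in the Appendix.
\end{proof}

For $k=0$ and $B=\lambda I$, the lemma suggests that $\lambda'\approx-8D\Gamma_N\lambda^3+c_*\lambda^4$. This has positive solutions tending to $0$ exactly when $\Gamma_N>0$. For small $k<0$, a stable equilibrium appears near $\lambda=|k|/(2D\Gamma_N)$.

\section{Formulation of the problem}\label{s3}

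Let $\Bl_r=\{|z|\le r\}$. All $C^j$ norms are defined through directional derivatives, so that they are invariant under rotations. For $n\in\{2,4\}$ and a large integer $K\ge12$, set
\[
G_n=(1+|z|^n)^{-q},\qquad \|f\|_*=\|f\|_{L^\infty(\R^N)}+\|f\|_{C^{n+1}(\Bl_1)},\qquad [f]_r=\sup_{z\in\Bl_r,\ |e|=1}|\partial_e^Kf(z)|.
\]
We take $n=2$, so that $G_n=G$, except in the proof of Theorem \ref{th4}. For a positive matrix $B$ we write $\eps=|B|$ for its operator norm. Let $\cS(L,\eps_0)$ be the set of $B$ with $\eps\le\eps_0$ and $B\ge(\eps/L)I$. All constants are uniform for $(\beta,\delta)$ in bounded sets.

After a rescaling, \eqref{CGL} takes the form
\begin{equation}\label{E}
U_\tau=(1+i\beta)\tr(B\nabla^2U)+F(U)+\tilde\alpha U,
\end{equation}
with constant $B$ and $\tilde\alpha$. The linear semigroup $e^{\tau\mathcal H}$, where $\mathcal H=(1+i\beta)\tr(B\nabla^2)$, has a complex Gaussian kernel. For $\tau\le1$, the modulus of this kernel integrates $e^{|z|/\sqrt\eps}$ uniformly, and
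\begin{equation}\label{sg}
\|e^{\tau\mathcal H}f\|_\infty\le C\|f\|_\infty,\qquad \|e^{\tau\mathcal H}\dv(Bf)\|_\infty\le C\sqrt{\eps/\tau}\,\|f\|_\infty,
\end{equation}
with $C=C(\beta,N)$. For a cut-off function $\chi$ we shall use the identity
\begin{equation}\label{cut}
\chi\mathcal HZ=\mathcal H(\chi Z)+Z\mathcal H\chi-2(1+i\beta)\dv(ZB\nabla\chi).
\end{equation}

The function $U_*=(1-\tau+|z|^n)^{-q}$ solves $U_\tau=F(U)$. Fix $\sigma>0$. By Gronwall's lemma, if the right-hand side below is small, then $U$ exists on $[0,1-e^{-3\sigma}]$ and satisfies there
\begin{equation}\label{rough}
\|U(\tau)-U_*(\tau)\|_\infty\le C_\sigma\big(\|U(0)-G_n\|_\infty+\eps+|\tilde\alpha|\big).
\end{equation}
The renormalized solution after a similarity time $\sigma'$ is
\begin{equation}\label{hat}
\hat U(z)=e^{-q\sigma'}\,U\big(e^{-\sigma'/n}z,\,1-e^{-\sigma'}\big).
\end{equation}

\begin{prop}[One step]\label{step}
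There is $\sigma\ge10$ such that, for every large $K$, there are $A_0$ and an arbitrarily small $\eta_0>0$ with the following properties. Let $B\in\cS(L,\eps_0)$, $|\tilde\alpha|\le\eps$ and $\sigma'\in[\sigma,3\sigma]$. Let $U_0=U(0)$ be $C^K$ on $\Bl_1$, with $\|U_0-G_n\|_\infty\le\eta_0$.

\textup{(i)} If $\eps_0$ is small in terms of $L$, then $[\hat U]_2\le\frac14([U_0]_1+A_0)$.

\textup{(ii)} Assume also that $[U_0]_1\le A$, $\|U_0-G_n\|_*\le\eta_0$, $U_0(0)=1$ and
\[
|U_0|^{1-p}=1+\zeta|z|^2+|z|^n+O(|z|^{n+1}),
\]
where $\zeta=0$ if $n=2$ and $|\zeta|\le\sqrt\eps$ if $n=4$. If $\eps_0$ is small in terms of $A$ and $L$, then, with $C=C(A,L)$,
\[
\|\hat U-G_n\|_*\le\tfrac14\|U_0-G_n\|_*+C(\eps+|\zeta|),\qquad|\hat U(0)-1|\le C\eps.
\]
Moreover, the Taylor coefficients of order at most $n$ of $|\hat U|^{1-p}$ at $0$ are within $C\eps$ of those of $1+e^{\sigma'/2}\zeta|z|^2+|z|^n$.
\end{prop}

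The proof is given in Subsection \ref{tech}. We fix $\sigma$, $K$, $\eta_0$ and $A_0$ accordingly.

\begin{definition}[The trap]
We say that $u$ is \emph{$(A,L,\eps_0)$-trapped} at time $t$ if $|u(t)|$ attains its maximum at a unique point $x(t)$ and, in the notation of Section \ref{s2},
\[
B\in\cS(L,\eps_0),\qquad|\alpha|e^{-s}\le\eps,\qquad\|U^t-G\|_*\le\eta_0,\qquad[U^t]_1\le A,
\]
where $U^t(z)=W(B^{-1/2}z,s)$ is required to be $C^K$ on $\Bl_1$.
\end{definition}

Note that $U^t(0)=1$ and $|U^t|^{1-p}=1+|z|^2+O(|z|^3)$. With $\tau$ defined as $e^s$ times the time elapsed since $t$, the function $U^t$ is the initial value of a solution of \eqref{E} with $\tilde\alpha=\alpha e^{-s}$.

\begin{lemma}[Recentering]\label{rec}
Let $\hat U(z)=c\,u(x_1+Pz,t)$, with $c\in\C$ and $P$ invertible, satisfy $\|\hat U-G\|_*\le\eta_0/2$ and $[\hat U]_2\le A$. Assume that $\hat U(0)-1$ and the Taylor coefficients of order at most $2$ of $|\hat U|^{1-p}-1-|z|^2$ are bounded by $\eta'$. If $\eta'$ is small in terms of $A$, then $|u(t)|$ has a unique maximum point, and
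\begin{gather*}
U^t(z)=c'\hat U(z'+Rz),\qquad|c'-1|+|z'|+|R^TR-I|\le C\eta',\qquad B=e^{-s}(PRR^TP^T)^{-1},\\
\|U^t-G\|_*\le\|\hat U-G\|_*+C(A)\eta',\qquad[U^t]_1\le(1+C\eta')A .
\end{gather*}
\end{lemma}

\begin{proof}
The function $|\hat U|^{1-p}$ is uniformly convex on $\Bl_1$, so it has a single critical point $z'=O(\eta')$ there. Outside $\Bl_1$ we have $|\hat U|\le2^{-m}+\eta_0$, so $z'$ is the global maximum point of $|\hat U|$. The first line then follows from the definition of $U^t$. The second follows because $G$ is radial, $(1+|z|)\nabla G$ is bounded, and $\hat U$ is bounded in $C^4(\Bl_2)$.
\end{proof}

\section{Existence}\label{s4}

\subsection{Proof of the existence assuming technical results}

\begin{prop}[Reduction to a finite dimensional problem]\label{red}
Let $A\ge A_0$, $L\ge2$, and let $\eps_0$ be small in terms of $A$ and $L$. Let $u$ be $(A,L/2,\eps_0/2)$-trapped at a time with $s=s_0$, and put $s_2=s_0+\eps(s_0)^{-1/2}$. There is $s_1\le s_0+2\sigma$ such that $u$ is $(A,L,\eps_0)$-trapped for $s_1\le s<s_*$, where $s_*\in(s_2,\infty]$ is the first time at which $B$ reaches the boundary of $\cS(L,\eps_0)$. Moreover,
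\[
|B(s)-B(s_0)|\le C\eps(s_0)^{3/2}\quad\text{on }[s_1,s_2].
\]
On $[s_2,s_*)$ we have
\begin{gather}
\|U^t-G\|_*+|\omega-1|\le C\eps,\qquad|\xi|\le C\sqrt\eps,\qquad|Y_j-\bar Y_j(B)|\le C\eps^{j/2+3}\quad(j\le6),\label{r1}\\
B'=\bar\cF(B)+O(\eps^5),\qquad\theta'=-2m\beta D\tr B+\Theta(B)+O(\eps^3),\label{r2}
\end{gather}
where $\Theta$ is a fixed quadratic form. If $s_*=\infty$, then $u$ blows up in finite time $T$, and $x(t)$ converges to a point $a$. In that case,
\begin{equation}\label{r3}
T-t=e^{-s}(1+O(\eps)),\qquad|x(t)-a|\le C\sqrt{\eps\,e^{-s}} .
\end{equation}
\end{prop}

The proof is given in Subsection \ref{tech}. By Lemma \ref{alg}, on $[s_2,s_*)$ the matrix $M=B^{-1}$ satisfies
\begin{equation}\label{M}
M'=4kI+8D\big(4\gamma^2B+\beta(3\gamma-\beta)(\tr B)I\big)+O(|k|\eps+\eps^2).
\end{equation}
Let $M_-=1/\eps$ and $M_+$ be the extreme eigenvalues of $M$. They are Lipschitz functions of $s$. If $k=0$, then almost everywhere
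\[
(M_+-M_-)'\le-32D\gamma^2\,\frac{M_+-M_-}{M_+M_-}+C\eps^2 .
\]
Since $M_+M_-\le L\eps^{-2}$, we obtain
\begin{equation}\label{gap}
M_+-M_-\le\max\{(M_+-M_-)(s_2),\,C\}.
\end{equation}
Suppose in addition that $s_*=\infty$ and $\eps\to0$, and put $\lambda=N/\tr M$. By \eqref{gap}, $B=\lambda I+O(\lambda^2)$ and $\tr B=N\lambda+O(\lambda^3)$. We now take the trace in $M'=-M\bar\cF(B)M+O(\eps^3)$ and keep the quartic term of $\bar\cF$. This gives
\begin{equation}\label{lam}
\lambda'=-8D\Gamma_N\lambda^3+c_*\lambda^4+O(\lambda^5).
\end{equation}

\begin{prop}\label{crit}
Let $k=0$ and $\Gamma_N>0$. In Proposition \ref{red}, if $\eps_0$ is small enough, then $s_*=\infty$ and \eqref{profile} holds.
\end{prop}

\begin{proof}
We have $0<\tr B\le N\eps$, so \eqref{M} gives
\[
M_-'\ge8D\min(4\gamma^2,\Gamma_N)\,\eps-C\eps^2\ge c/M_-,\qquad c>0 .
\]
Hence $\eps$ decreases. By \eqref{gap}, $M_+/M_-\le\max\{\frac23L,1+C\eps_0\}<L$. Therefore $s_*=\infty$ and $\eps\to0$.

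By \eqref{lam}, $(\lambda^{-2})'=16D\Gamma_N-2c_*\lambda+O(\lambda^2)$. Integrating, and inserting the result back into the equation, we get
\[
\lambda=mb\,s^{-1/2}+\lambda_1s^{-1}+O(s^{-3/2}\log s),
\]
where $\lambda_1$ depends only on $p,\beta,\delta,N$. By \eqref{r2}, $\theta'=-2Nm\beta D\lambda+\Theta(I)\lambda^2+O(\lambda^3)$. Hence
\[
\theta=\theta_1+\nu\sqrt s+\mu\log s+O(s^{-1/2}\log s),\qquad\mu=-2Nm\beta D\lambda_1+\Theta(I)m^2b^2 .
\]
Finally,
\[
u(x,t)=e^{qs+i\theta}\,U^t\big(e^{s/2}B^{1/2}(x-x(t))\big).
\]
By \eqref{r1} and \eqref{r3}, we may replace $U^t$ by $G$, $B$ by $mb\,s^{-1/2}I$, $x(t)$ by $a$ and $e^{-s}$ by $T-t$, at the cost of an error $O(s^{-1/2})$ in $(T-t)^qu$. This gives \eqref{profile}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2} \textup{(iv)}]
For the data $\Lambda u_0$, the function $U_0=U^t|_{t=0}$ does not depend on $\Lambda$, while $B=\Lambda^{1-p}B_0$ and $\tilde\alpha=\Lambda^{1-p}\tilde\alpha_0$. Let $U_0$ be smooth and nonzero on $\Bl_r$. The solution of $U_\tau=F(U)$ with data $U_0$ is
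\[
U^{\rm ode}=U_0\,(1-\tau|U_0|^{p-1})^{-q}.
\]

We claim that its renormalization \eqref{hat} tends to $G$ in $\|\cdot\|_*$ as $\sigma'\to\infty$. Convergence in $C^3(\Bl_1)$ follows from Taylor's formula. For any small $r'>0$, the relative error is $O(r')$ where $e^{-\sigma'/2}|z|\le r'$. Elsewhere both functions are $O_{r'}(e^{-m\sigma'})$. This proves the claim.

Fix $\sigma'\ge1$ such that this distance is at most $\eta_0/4$, $2e^{-\sigma'/2}\le r/2$, and $|\tilde\alpha_0|e^{-\sigma'}\le|B_0|/2$. Let $\Lambda\to\infty$. Since $U^{\rm ode}$ is uniformly continuous, Duhamel's formula and Gronwall's lemma give $U\to U^{\rm ode}$ uniformly on $\R^N\times[0,1-e^{-\sigma'}]$. By Lemma \ref{visc} below, $\hat U$ is bounded in $C^K(\Bl_2)$, so the convergence also holds in $C^3(\Bl_2)$. Lemma \ref{rec} shows that $u$ is then trapped, with $A$ and $L$ independent of $\Lambda$ and with $\eps\to0$. Proposition \ref{crit} applies.
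\end{proof}

\subsection{Proof of the technical results}\label{tech}

The nonlinearity need not be smooth at $0$, and the solution may be rough far from its peak. The next lemma deals with both difficulties.

\begin{lemma}\label{visc}
Let $U$ solve \eqref{E} on $[0,\tau_1]$, with $\frac12\le\tau_1\le1$, $|\tilde\alpha|\le1$ and $B\in\cS(L,\eps_0)$. Assume that $|U|\le H$ everywhere and $|U|\ge1/H$ on $\Bl_r$. Let $\tilde F\in C_c^\infty(\C)$ equal $F$ on $\{1/H\le|u|\le H\}$. Let $\tilde U$ solve \eqref{E} with $\tilde F$ in place of $F$, where $|\tilde U(0)|\le H$ and $\tilde U(0)=U(0)$ on $\Bl_{3r/4}$. If $\eps_0$ is small in terms of $H,r,L,K,\tilde F$, then
\[
\|(U-\tilde U)(\tau)\|_{C^K(\Bl_{r/2})}\le\eps\qquad\text{for }\tfrac12\le\tau\le\tau_1 .
\]
If moreover $\|\tilde U(0)\|_{C^K(\R^N)}\le A$, then $\|\tilde U\|_{C^K}\le C(A)$, and $\tilde U$ is within $C(A)(\eps+|\tilde\alpha|)$ in $C^{K-2}$ of the solution of $U_\tau=\tilde F(U)$ with the same data.
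\end{lemma}

\begin{proof}
The difference $Z=U-\tilde U$ solves a linear equation with a bounded potential. Its initial value and its source $F(U)-\tilde F(U)$ are bounded and vanish on $\Bl_{3r/4}$. Gronwall's lemma in the supremum norm with weight $\exp(-\operatorname{dist}(z,\Bl_{r/2})/\sqrt\eps)$ gives $|Z|\le Ce^{-r/(4\sqrt\eps)}$ on $\Bl_{r/2}$. Interior parabolic regularity in the variable $B^{-1/2}z$ gives $|\nabla^jZ|\le C_j\eps^{-j/2}$ on $\Bl_{r/2}$ for $\tau\ge\frac12$. The first claim follows by interpolation.

The $C^K$ bound follows from \eqref{sg} and Gronwall's lemma, by induction on the order of the derivative. Then $\tilde U$ solves the ODE with a source of size $C(A)(\eps+|\tilde\alpha|)$ in $C^{K-2}$, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
In this proof $C$ depends only on $p,\beta,\delta,N$, and subscripts indicate further dependence. We fix $\sigma$ in Step 3, and then $K$, $\eta_0$ and $A_0$ in Step 2. We write $\eta=\|U_0-G_n\|_\infty$ in Steps 1 and 2, and $\eta=\|U_0-G_n\|_*$ in Step 3.

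\emph{Step 1: The outer region.} Let $Z=U-U_*$; by \eqref{rough} we may assume $|Z|\le1$. Let $\chi$ vanish on $\Bl_{1/8}$ and equal $1$ outside $\Bl_{1/4}$. On the support of $\chi$, $U_*$ is bounded independently of $\sigma$, so $|F(U)-F(U_*)|\le C|Z|$ there. By \eqref{cut}, \eqref{sg} and Gronwall's lemma,
\[
\|\chi Z(\tau)\|_\infty\le C\eta+C\sqrt\eps\sup_\tau\|Z\|_\infty+C_\sigma\eps\le C\eta+C_\sigma\eps .
\]
Since the renormalization of $U_*$ is $G_n$, we obtain
\begin{equation}\label{out}
|\hat U(z)-G_n(z)|\le Ce^{-m\sigma}\eta+C_\sigma\eps\qquad\text{for }|z|\ge\tfrac14e^{\sigma'/n}.
\end{equation}

\emph{Step 2: The highest derivative.} We apply Lemma \ref{visc} with $r=1$ and with $H$, $\tilde F$ depending only on $\sigma$. We take $\tilde U(0)=G_n+\chi(U_0-G_n)$, where now $\chi=1$ on $\Bl_{3/4}$ and $\chi$ is supported in $\Bl_1$. Put $g(\tau)=[\tilde U(\tau)]_\infty$. Interpolation on $\Bl_1$ gives $g(0)\le2[U_0]_1+C_K$.

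The solution $\tilde U_*$ of $U_\tau=\tilde F(U)$ with data $G_n$ has bounded derivatives of all orders. As in \eqref{rough}, $\|\tilde U-\tilde U_*\|_\infty\le\eta_1:=C_\sigma(\eta+\eps)$. The Landau--Kolmogorov inequality, applied to $\tilde U-\tilde U_*$, gives
\[
\|\partial_e^j\tilde U\|_\infty\le C_{K,\sigma}\big(1+\eta_1^{1-j/K}(1+g)^{j/K}\big),\qquad1\le j<K .
\]
Now $\partial_e^K\tilde F(\tilde U)-\tilde F'(\tilde U)\partial_e^K\tilde U$ is a sum of terms, each containing at least two such derivatives, whose orders add up to $K$. It is therefore bounded by
\[
C_{K,\sigma}\big((1+g)^{1-1/K}+\eta_1(1+g)\big)\le g+C_{K,\sigma},
\]
provided that $\eta_0$ and $\eps_0$ are small in terms of $K$ and $\sigma$. By Duhamel's formula and Gronwall's lemma, $g(\tau)\le C_\sigma g(0)+C_{K,\sigma}$, where $C_\sigma$ \emph{does not depend on $K$}. Since $2e^{-\sigma/n}\le\frac12$, Lemma \ref{visc} yields
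\[
[\hat U]_2\le e^{-K\sigma/n}\big(2C_\sigma[U_0]_1+C_{K,\sigma}\big).
\]
This proves (i) for all large $K$.

\emph{Step 3: The inner region.} On $\Bl_1$ write $U_0=V_0^{-q}e^{im\Psi_0}$, with $\Psi_0(0)=0$ and $V_0=1+\zeta|z|^2+|z|^n+R$. Then $R$ vanishes to order $n+1$ at $0$, and
\[
\|R\|_{C^{n+1}(\Bl_1)}+\|\Psi_0\|_{C^{n+1}(\Bl_1)}\le C\eta.
\]
The ODE solution is $(V_0-\tau)^{-q}e^{im\Psi_0}$. Enlarging $H$, we may assume that it obeys the same bounds as $U$. By Lemma \ref{visc}, it differs from $U(1-e^{-\sigma'})$ by at most $C_{A,L}\eps$ in $C^{K-2}(\Bl_{1/2})$. With $z'=e^{-\sigma'/n}z$, its renormalization is
\[
\big(1+e^{\sigma'/2}\zeta|z|^2+|z|^n+e^{\sigma'}R(z')\big)^{-q}e^{im\Psi_0(z')} .
\]
This proves the claims on $\hat U(0)$ and on the Taylor coefficients.

By Taylor's formula, this function is within $Ce^{-\sigma/n}\eta+C_\sigma|\zeta|$ of $G_n$ in $C^{n+1}(\Bl_1)$. For $|z'|\le\frac14$ we have $e^{\sigma'}|R(z')|\le C\eta|z'||z|^n$ and $|\Psi_0(z')|\le C\eta|z'|$. There, the difference with $G_n$ is at most
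\[
C\eta|z'|(1+|z|^n)^{-m}+C_\sigma|\zeta|\le Ce^{-\sigma\min(m,1/n)}\eta+C_\sigma|\zeta| .
\]
Together with \eqref{out}, this proves (ii) once $\sigma$ is fixed large enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{red}]
\emph{Step 1: Persistence of the trap.} Let $t_0$ be the initial time, and define
\[
t_{j+1}=t_j+e^{-s(t_j)}(1-e^{-\sigma}).
\]
Suppose that $u$ is trapped at $t_j$. Apply Proposition \ref{step}, and then Lemma \ref{rec} with $\eta'=C\eps$. At the time $t=t_j+e^{-s(t_j)}(1-e^{-\sigma'})$, for any $\sigma'\in[\sigma,3\sigma]$, we obtain
\begin{gather*}
s(t)=s(t_j)+\sigma'+O(\eps),\qquad B(t)=B(t_j)+O(\eps^2),\qquad|x(t)-x(t_j)|\le C\sqrt{\eps e^{-s}},\\
\|U^t-G\|_*\le\tfrac14\|U^{t_j}-G\|_*+C\eps<\eta_0,\qquad[U^t]_1<A,\qquad|\alpha|e^{-s}<\eps .
\end{gather*}
These times cover $[t_{j+1},t_{j+2}]$. By induction, $u$ is trapped from $s_1=s(t_1)$ until $B$ reaches the boundary of $\cS(L,\eps_0)$. The same estimates give the bound on $[s_1,s_2]$, the inequality $s_*>s_2$, and \eqref{r3} when $s_*=\infty$. They also give $\|U^t-G\|_*\le C(\eps+4^{-j})$ on $[t_j,t_{j+1}]$.

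For $s\ge s_2$ we have $1/\eps(s)\le1/\eps(s_0)+C(s-s_0)\le C(s-s_0)^2$. Hence, for each fixed $c>0$ and for $\eps_0$ small,
\begin{equation}\label{trans}
e^{-c(s-s_1)}\le\eps(s)^3\qquad\text{on }[s_2,s_*).
\end{equation}
In particular $\|U^t-G\|_*\le C\eps$ there.

\emph{Step 2: The Taylor coefficients.} On $[s_1,s_*)$ the point $x(t)$ is smooth by the implicit function theorem. Since $U^t$ is bounded in $C^K(\Bl_1)$, we have $|Y_j|\le C\eps^{j/2}$ for $j\le K$. Thus (H) applies. It gives the bounds on $\omega$ and $\xi$, as well as $|\eps'|\le C\eps^2$.

Put
\[
e_j=Y_j-\bar Y_j(B),\qquad E_j=\max_{i\le j}\eps^{-i/2}|e_i|,\qquad\varpi=e^{-(s-s_1)/8}.
\]
We have $|\alpha|e^{-s}\le C\eps\varpi$. Up to the terms containing $\alpha$, \eqref{sys} and \eqref{res} give
\begin{equation}\label{e}
e_j'+r_je_j=\big[\cG_j(B,\bar Y+e)-\cG_j(B,\bar Y)\big]-\partial_B\bar Y_j\big[\cF(B,\bar Y+e)-\cF(B,\bar Y)\big]+\mathcal R_j(B).
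\end{equation}
By (H), for $j\le K-2$,
\[
\eps^{-j/2}|e_j'+r_je_j|\le C(\eps E_{j+2}+\eps^3+\eps\varpi).
\]
Recall that $r_j\ge\frac12$, that $|\eps'|\le C\eps^2$ and that $E_K\le C$. Integrating, we obtain successively
\[
E_{K-2l}\le C(\eps^l+\varpi),\qquad l=1,2,3 .
\]
By \eqref{trans}, $E_6\le C\eps^3$ for $s\ge s_2$. This completes \eqref{r1}. Then \eqref{r2} follows from (H), since the linear part of $\theta'$ evaluated at $\bar Y(B)$ is $-2m\beta D\tr B$.
\end{proof}

\section{Single point blow-up and final profile}\label{s5}

We need a version of the criterion of Giga and Kohn \cite{GK} that is uniform in the diffusion coefficient.

\begin{lemma}\label{GK}
There are $\eta_2,C>0$ with the following property. Let $U$ solve \eqref{E} on $[0,1)$, with $B=\eps I$, $\eps\le1$ and $|\tilde\alpha|\le1$. If $|U|\le\eta_2(1-\tau)^{-m}$ for $|z-z_0|\le1$, then $|U|\le C$ for $|z-z_0|\le\frac12$.
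\end{lemma}

\begin{proof}
Let $r_0=\frac1{4p}<m$. Suppose that $|U|\le C(1-\tau)^{-r}$, with $r>r_0$, on the support of a cut-off function $\chi$ inside the unit ball around $z_0$. By \eqref{cut} and \eqref{sg}, the function $g(\tau)=\|\chi U(\tau)\|_\infty$ satisfies
\[
g(\tau)\le C+C\int_0^\tau\frac{d\tau'}{\sqrt{\tau-\tau'}\,(1-\tau')^{r}}+C_1\eta_2^{p-1}\int_0^\tau\frac{g(\tau')}{1-\tau'}\,d\tau',
\]
where $C_1=C_1(p,\beta,\delta,N)$. The first integral is at most $C(1-\tau)^{-r'}$, where $r'=\max(r-\frac14,r_0)$. If $C_1\eta_2^{p-1}\le r_0/2$, Gronwall's lemma gives $g\le C(1-\tau)^{-r'}$. Starting from $r=m$ and using finitely many nested cut-offs, we reach the exponent $r_0$. At that stage $F(U)=O((1-\tau)^{-1/4})$, and one more use of Duhamel's formula shows that $U$ is bounded.
\end{proof}

Let $u$ satisfy \eqref{profile}. Near any $x\neq a$, $(T-t)^m|u|$ tends to $0$ uniformly. By Lemma \ref{GK} and scaling, $x$ is not a blow-up point. Schauder estimates then give the convergence $u(t)\to u^*$ in $C^2_{loc}(\R^N\setminus\{a\})$.

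To find the behavior of $u^*$ near $a$, we argue as in \cite{Z,MZ}. Put $\lambda(t)=mb\,S^{-1/2}$ and $\vartheta(t)=\theta_1+\nu\sqrt S+\mu\log S$. Fix a large $R$. For $x$ close to $a$, define $t_0$ and $\ell$ by $|x-a|=R\ell$ and $\ell^2=(T-t_0)/\lambda(t_0)$. The function
\[
U(z,\tau)=(T-t_0)^qe^{-i\vartheta(t_0)}\,u\big(a+\ell z,\ t_0+(T-t_0)\tau\big)
\]
solves \eqref{E} with $B=\lambda(t_0)I$. As $x\to a$, we have $B\to0$, $\tilde\alpha\to0$ and $U(0)\to G$ uniformly.

Since $\lambda(t)/(T-t)$ increases near $T$, \eqref{profile} gives $|U|\le\eta_2(1-\tau)^{-m}$ for $|z|\ge R-1$. By Lemma \ref{GK}, $U$ is bounded on the ball of radius $\frac12$ around $z_0=(x-a)/\ell$, uniformly in $x$ and in $\tau<1$. Applying \eqref{cut}, \eqref{sg} and Gronwall's lemma to $U-U_*$, we get $U(z_0,1)\to R^{-2q}$. In other words,
\[
u^*(x)\sim e^{i\vartheta(t_0)}\big(\lambda(t_0)|x-a|^2\big)^{-q}.
\]
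Since $|\log(T-t_0)|=S_x+O(\log S_x)$, undoing the normalization of $u$ gives the formula in Theorem \ref{th2} (ii).

\section{Sharpness of the range and stability}\label{s6}

\begin{prop}\label{rigid}
Let $k\le0$, and let $u$ have the quadratic profile. There are $A$ and $L$ such that, for every $\eps_0>0$, $u$ is $(A,L,\eps_0)$-trapped at all times close enough to $T$.
\end{prop}

\begin{proof}
After changing $\theta_*$ and $\ell$ by constants, we have
\[
\tilde U^t(z):=e^{-i\theta_*(t)}(T-t)^mu(x_*(t)+\ell(t)z,t)\to G\quad\text{uniformly}.
\]
Put $\tilde B(t)=(T-t)\ell(t)^{-2}$.

\emph{Step 1: $\tilde B\to0$.} The bound $|u|\le C(T-t)^{-m}$ and parabolic regularity give $|\nabla u|\le C(T-t)^{-m-1/2}$ near $T$. Hence $\tilde B$ is bounded. Suppose that $\tilde B(t_j)\to B\ne0$ along a sequence $t_j\to T$. Then $B$ is positive definite, since the condition numbers are bounded.

Along a subsequence, the functions
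\[
e^{-i\theta_*(t_j)}(T-t_j)^m\,u\big(x_*(t_j)+y\sqrt{T-t_j},\ t_j+(T-t_j)\tau\big)
\]
converge locally uniformly, for $|\tau|\le\frac12$, to a solution $U$ of the equation with $\alpha=0$. We have $U(y,0)=G(B^{1/2}y)$. Since $G=|G|^{1+i\delta}$, each $U(\cdot,\tau)$ is a constant multiple of $|U(\cdot,\tau)|^{1+i\delta}$. So the phase $\psi$ of $U$ does not depend on $y$. By \eqref{vpsi} at $\tau=0$, the function
\[
-\frac{2\beta D\tr B}{1+By\cdot y}+\frac{4D\gamma|By|^2}{(1+By\cdot y)^2}
\]
is constant. It tends to $0$ at infinity, so $\beta=\gamma=0$. Then $\delta=0$ and $k=mp>0$, a contradiction.

\emph{Step 2: Regularity.} Let $T-t_j=e^{-j\sigma}T$. Then $\tilde U_j=\tilde U^{t_j}$ is the initial value of a solution of \eqref{E} with $B=\tilde B(t_j)$ and $\tilde\alpha_j=\alpha(T-t_j)$. Let $\hat U_j$ be its renormalization with $\sigma'=\sigma$. By \eqref{rough}, $\hat U_j\to G$ uniformly. By construction,
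\[
\tilde U_{j+1}(z)=e^{i\vartheta_j}\hat U_j(z_j+R_jz),\qquad\ell(t_{j+1})=e^{-\sigma/2}\ell(t_j)R_j,
\]
for some $\vartheta_j$ and $z_j$. Both $\tilde U_{j+1}$ and $\hat U_j$ tend to $G$ uniformly, so $z_j\to0$ and $R_j^TR_j\to I$. Hence $|\tilde B(t_{j+1})|/|\tilde B(t_j)|\to1$, and therefore $\tilde\alpha_j=o(|\tilde B(t_j)|)$.

For large $j$, $[\tilde U_j]_1$ is finite by interior regularity, and Proposition \ref{step} (i) gives
\[
[\tilde U_{j+1}]_1\le\tfrac13([\tilde U_j]_1+A_0).
\]
So $[\tilde U_j]_1$ and $[\hat U_j]_2$ are bounded. By interpolation, $\hat U_j\to G$ in $C^3(\Bl_2)$. Lemma \ref{rec} shows that $u$ is trapped at the times $t_j$, with fixed $A$ and $L$ and with $\eps\to0$. Apply Proposition \ref{red} from each $t_j$. The corresponding intervals $[s_1,s_2]$ overlap and cover all late times, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
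If $k=0$ and $|\delta|<\delta_N$, existence follows from Theorem \ref{th2} (iv).

Conversely, let $u$ have the quadratic profile. By Proposition \ref{rigid}, Proposition \ref{red} applies with $s_*=\infty$ and $\eps\to0$, so that $\tr M\to\infty$. If $k<0$, then \eqref{M} gives $\tr M'\to4Nk<0$, which is impossible. If $k=0$, then \eqref{lam} holds with $\lambda>0$ and $\lambda\to0$. If moreover $|\delta|\ge\delta_N$, Lemma \ref{alg} (ii) and (iii) give $\lambda'>0$ for large $s$, which is again impossible.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th2}]
Parts (i) and (ii) follow from Propositions \ref{rigid} and \ref{crit} and from Section \ref{s5}.

For (iii), let $u_0\in\cO$ and take $t_0$ close to $T$. After enlarging $A$ and $L$, the solution satisfies the hypothesis of Proposition \ref{crit} at $t_0$, with strict inequalities. By continuous dependence in $L^\infty$ and interior regularity near the peak, $x(t_0)$, $B(t_0)$ and $U^{t_0}$ depend continuously on the data, the last in $L^\infty\cap C^K(\Bl_1)$. Uniqueness of the maximum point persists, as in Lemma \ref{rec}. Hence nearby solutions satisfy the same hypothesis, and their data lie in $\cO$.

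As in Step 1 of the proof of Proposition \ref{red}, the blow-up time and point of each of these solutions are within $Ce^{-s(t_0)/2}$ of $t_0$ and $x(t_0)$. Since $t_0$ can be taken arbitrarily close to $T$, continuity follows.
\end{proof}

\section{Blow-up beyond the critical curve}\label{s7}

\subsection{Proof of Theorem \ref{th3}}

In this subsection $\eps$ denotes the small constant $|k|/(2D\Gamma_N)$. It will be comparable to $|B|$. Since $-4k=8D\Gamma_N\eps$, Lemma \ref{alg} gives
\begin{equation}\label{lin}
\bar\cF(\eps\hat B)=-\eps^3\hat B^2\cL(\hat B-I)+O(\eps^4),\qquad\cL E=8D\big(4\gamma^2E+\beta(3\gamma-\beta)(\tr E)I\big).
\end{equation}
The remainder is analytic in $\hat B$, so it is $O(\eps^4)$ in $C^1$ on bounded sets. On symmetric matrices, $\cL$ is a symmetric operator whose eigenvalues belong to $\{32D\gamma^2,8D\Gamma_N\}$. They are bounded below by a positive constant for $(\beta,\delta)$ near $(\beta_0,\delta_0)$.

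\medskip\noindent\textbf{Part 1: Trapping.}
Fix $A>\max(A_0,[G]_1)$. Consider the data whose solution, at some positive time, satisfies the conditions of the $(A,2,2\eps)$-trap strictly, together with $|B-\eps I|<\eps^{3/2}$. As in Section \ref{s6}, they form an open set.

This set contains the radial function $\Lambda(\chi G)(x/\ell)$, where $\chi$ is a radial cut-off equal to $1$ on a large ball, $\Lambda$ is large, and $\Lambda^{1-p}\ell^{-2}=\eps$. Indeed, this function is trapped at $t=0$ with $B=\eps I$, and Step 1 of the proof of Proposition \ref{red} gives the strict inequalities at $t_1$.

For data in this set, Proposition \ref{red} with $L=4$ gives $\hat B=B/\eps=I+O(\sqrt\eps)$ at $s=s_2$. For $s\ge s_2$, \eqref{r2} and \eqref{lin} give
\[
\hat B'=-\eps^2\cL(\hat B-I)+O(\eps^2|\hat B-I|^2+\eps^3).
\]
Hence $s_*=\infty$, and $\hat B=I+O(\eps)$ for large $s$. So $u$ blows up, and for large $s$
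\begin{equation}\label{close}
\|W(s)-G(\sqrt\eps\,\cdot)\|_\infty\le C\eps .
\end{equation}
By \eqref{r3} and Lemma \ref{GK}, $a$ is the only blow-up point when $\eps$ is small.

\medskip\noindent\textbf{Part 2: Difference of two solutions.}
The function $W$ solves
\begin{equation}\label{W}
W_s=\omega^{-1}\big((1+i\beta)\Delta W+F(W)+\alpha e^{-s}W\big)-(\tfrac12y-\xi)\cdot\nabla W-(q+i\theta')W .
\end{equation}
It is bounded in $C^2(\R^N)$ by Schauder estimates. Take two solutions from Part 1, possibly with different values of $\alpha$, and take $\tau\in[0,1]$. Set $d(s)=W_1(s+\tau)-W_2(s)$, and let $\df$ denote the corresponding difference of any other quantity.

Fix $s_3$ so large that \eqref{r1} and $\hat B=I+O(\eps)$ hold for both solutions when $s\ge s_3-1$. For $s_4>s_3$, put
\[
\langle g\rangle=\sup_{s_3\le s\le s_4}e^{\varkappa s}|g(s)|,
\]
where $\varkappa$ is half the least eigenvalue of $\eps^2\cL$. We write $g_1\lesssim g_2$ for $g_1\le Cg_2+C_*$. Here $C$ is independent of $\eps$, while $C_*$ may depend on $\eps$ and on the two solutions, but not on $\tau$ or $s_4$. The constant $C_*$ absorbs the values near $s_3$ and all terms containing $\alpha$.

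Let $J\ge6$ be an integer, fixed below independently of $K$, and take $K\ge J+N+6$. Define
\[
X=\sum_{j\le J}\eps^{-j/2}\langle\nabla^jd(0)\rangle .
\]
The Taylor coefficients of $W$ and those of $(V,\Psi)$, scaled as in (H), are smooth functions of each other. We shall prove that $X\lesssim\eps X$.

\emph{Step 1: Two more derivatives.} We claim that
\begin{equation}\label{two}
\eps^{-j/2}\langle\nabla^jd(0)\rangle\lesssim X\qquad\text{for }j\le J+2 .
\end{equation}
By (H), $\langle\df\omega\rangle+\langle\df\theta'\rangle\lesssim\eps X$ and $\langle\df\xi\rangle\lesssim\sqrt\eps X$. So \eqref{W} gives
\[
d_s=\omega_1^{-1}(1+i\beta)\Delta d-(\tfrac12y-\xi_1)\cdot\nabla d+\cP d+f,
\]
where $\cP(y,s)$ is a bounded $\R$-linear map and $\langle\|f\|_\infty\rangle\lesssim X$. On the ball $|y|\le\frac34\eps^{-1/2}$, the $C^K$ bound in the trap gives, for $j\le K-2$,
\[
|\nabla^j\cP|\le C\eps^{j/2},\qquad\big\langle\sup|\nabla^jf|\big\rangle\lesssim\eps^{j/2}X.
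\]

Let $\varrho=e^{-c|y|^2}$ with $c=c(\beta)$ small, and let $\|\cdot\|_\varrho$ be the norm of $L^2(\varrho\,dy)$. Suppose that $g$ solves the equation of $d$, with $\cP-\frac j2$ in place of $\cP$ and with a source $\tilde f$. Integration by parts gives
\begin{equation}\label{en}
\frac12\frac d{ds}\|g\|_\varrho^2\le\int\Big(C_0-\frac j2-\frac c4|y|^2\Big)|g|^2\varrho+\|\tilde f\|_\varrho\|g\|_\varrho ,
\end{equation}
where $C_0$ is independent of $j$, $K$ and $\eps$. The same holds with $c/2$ in place of $c$. We fix $J\ge2C_0+4$.

Let $\chi=\chi_0(\sqrt\eps y)$, where $\chi_0=1$ on $\Bl_{1/4}$ and $\chi_0$ is supported in $\Bl_{1/2}$. Put $Z_j=\langle\|\nabla^j(\chi d)\|_\varrho\rangle$. Inequality \eqref{en} for $g=d$, with the weight $\varrho^{1/2}$, gives
\begin{equation}\label{glob}
\langle\|d\|_{\varrho^{1/2}}\rangle\lesssim Z_0+X .
\end{equation}

Next apply \eqref{en} to $g=\nabla^j(\chi d)$, for $J\le j\le J+N+2$. The terms in which derivatives fall on $\chi$ through the diffusion or the drift are supported where $|y|\ge\frac14\eps^{-1/2}$. There, interior estimates bound the derivatives of $d$ by nearby $L^2$ norms of $d$ and by the source, with a loss polynomial in $1/\eps$. On the other hand, passing from $\varrho^{1/2}$ to $\varrho$ gains a factor $e^{-c'/\eps}$ with $c'>0$. By \eqref{glob}, these terms contribute $\lesssim\eps^K(Z_0+X)$. Hence
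\[
Z_j\lesssim\eps^{j/2}X+\sum_{i<j}\eps^{(j-i)/2}Z_i,\qquad J\le j\le J+N+2 .
\]

Put $Z=\sum_{j=J}^{J+N}Z_j$. The Gaussian Poincar\'e inequality gives $\|g\|_\varrho\le C\|g\|_{L^2(\Bl_1)}+C\|\nabla g\|_\varrho$. Combined with Taylor's formula and the embedding $H^N(\Bl_1)\subset L^\infty$, it yields
\[
Z_i\lesssim\eps^{i/2}X+Z\qquad\text{for }i<J.
\]
By induction, $Z_j\lesssim\eps^{j/2}X+\eps^{(j-J+1)/2}Z$ for $J\le j\le J+N+2$. Summing over $j$ gives $Z\lesssim\eps^{J/2}X$. Therefore $Z_j\lesssim\eps^{j/2}X$ for all $j\le J+N+2$, and \eqref{two} follows from the Sobolev embedding.

\emph{Step 2: Gain of a factor $\eps$.} Take differences in \eqref{sys}. By (H), \eqref{two} and $r_j\ge\frac12$,
\[
\eps^{-j/2}\langle\df Y_j\rangle\lesssim\eps X\qquad(j\le J).
\]
The same bound holds for $\df e_j$, because $\partial_B\bar Y_j=O(\eps^{j/2})$ and $\langle\df B\rangle\lesssim\eps X$.

Now take differences in \eqref{e}. The two brackets vanish when $e=0$, and $\eps^{-i/2}|e_i|\le C\eps^3$ for $i\le6$. Also $\partial_B\mathcal R_j=O(\eps^{j/2+2})$. So (H) gives
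\[
\eps^{-j/2}\langle\df e_j\rangle\lesssim\eps^2X\qquad(j\le4).
\]
Finally we write $B'=\bar\cF(B)+[\cF(B,\bar Y+e)-\cF(B,\bar Y)]$, up to the terms containing $\alpha$. By \eqref{lin} and $\hat B=I+O(\eps)$,
\[
\langle\df B'+\eps^2\cL\,\df B\rangle\lesssim\eps^4X .
\]
By the choice of $\varkappa$, this gives $\langle\df B\rangle\lesssim\eps^2X$. Altogether $X\lesssim\eps X$. Since $X$ is finite, we conclude that $X\le C_*$, uniformly in $\tau$ and $s_4$.

\medskip\noindent\textbf{Part 3: Conclusion.}
By Part 2 and \eqref{glob}, the quantities $\|d\|_{\varrho^{1/2}}$, $\df\omega$, $\df\xi$ and $\df\theta'$ are $O(e^{-\varkappa s})$, uniformly in $\tau\in[0,1]$.

Taking the two solutions equal, we see that $W(s)$, $\omega$, $\xi$ and $\theta'$ converge exponentially fast. Call the limits $W_\infty$, $\omega_\infty$, $\xi_\infty$ and $\Omega$. The convergence of $W$ is locally uniform, by the $C^2$ bound. Taking the second solution radial, we see that the limits are the same for all solutions, that $W_\infty$ is radial, and that $\xi_\infty=0$. Moreover $W_\infty$ is a stationary solution of \eqref{W} with $\alpha=0$, and $|\omega_\infty-1|+|\Omega|\le C\eps$.

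Integrating in $s$, we obtain
\[
e^{-s}=\omega_\infty(T-t)(1+o(1)),\qquad x(t)-a=o(e^{-s/2}),\qquad\theta=\Omega s+\theta_1+o(1).
\]
The theorem follows, with $Q(y)=(p-1)^{-q}\omega_\infty^{-m}W_\infty(y/\sqrt{\omega_\infty})$. The estimate on $Q$ comes from \eqref{close}. \qed

\subsection{Proof of Theorem \ref{th4}}

We use Proposition \ref{step} with $n=4$ and $L=1$, for radial solutions. At a time $t_j$, define $s_j$, $\ell_j$, $\zeta_j$ and $\eps_j$ by
\begin{gather*}
e^{-s_j}=|u(0,t_j)|^{1-p},\qquad U_j(z)=\frac{u(\ell_jz,t_j)}{u(0,t_j)},\qquad\eps_j=e^{-s_j}\ell_j^{-2},\\
|U_j|^{1-p}=1+\zeta_j|z|^2+|z|^4+O(|z|^5).
\end{gather*}
Put $t_{j+1}=t_j+e^{-s_j}(1-e^{-\sigma})$. The function $U_j$ is the initial value of a solution of \eqref{E} with $B=\eps_jI$ and $\tilde\alpha=\alpha\ell_j^2\eps_j$.

We start at $t_1=0$ with
\[
U_1=\chi(z)\,(1+\zeta_1|z|^2+|z|^4)^{-q},\qquad|\zeta_1|\le\sqrt{\eps_1},
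\]
where $\chi$ is a radial cut-off equal to $1$ on a large ball. We choose $\ell_1$ with $|\alpha|\ell_1^2\le1$, and then $s_1$ so large that $\eps_1$ is small. Thus $\eta_{(1)}:=\|U_1-G_4\|_*\le\eta_0$, and $[U_1]_1\le A$ for some $A\ge A_0$ independent of $\eps_1$.

Suppose that $|\zeta_j|\le\sqrt{\eps_j}$, $\eta_{(j)}:=\|U_j-G_4\|_*\le\eta_0$ and $[U_j]_1\le A$. By Proposition \ref{step} with $\sigma'=\sigma$, the function $U_{j+1}$ is obtained from $\hat U$ by a dilation and a multiplication, both with factors $1+O(\eps_j)$. Hence $[U_{j+1}]_1\le A$ and
\begin{gather*}
u(0,t_{j+1})=e^{q\sigma}u(0,t_j)(1+O(\eps_j)),\qquad\ell_{j+1}=e^{-\sigma/4}\ell_j(1+O(\eps_j)),\\
\eps_{j+1}=e^{-\sigma/2}\eps_j(1+O(\eps_j)),\qquad\zeta_{j+1}=e^{\sigma/2}\zeta_j+O(\eps_j),\qquad\eta_{(j+1)}\le\tfrac14\eta_{(j)}+C\sqrt{\eps_j}\le\eta_0 .
\end{gather*}

Only the condition on $\zeta_j$ can fail, and we enforce it by choosing $\zeta_1$. Suppose that, for $\zeta_1$ in a compact interval $I_j$, we have $|\zeta_i|\le\sqrt{\eps_i}$ for all $i\le j$, and that $\zeta_j/\sqrt{\eps_j}$ takes both values $\pm1$ on $I_j$. This holds for $I_1=[-\sqrt{\eps_1},\sqrt{\eps_1}]$. The function $\zeta_{j+1}/\sqrt{\eps_{j+1}}$ is continuous on $I_j$, and it takes values above $1$ and below $-1$. So there is an interval $I_{j+1}\subset I_j$ with the same property at step $j+1$. We pick $\zeta_1\in\bigcap_jI_j$.

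For this choice, $\eps_j$ decays geometrically, $\eta_{(j)}\to0$, and $t_j\to T<\infty$ with $T-t_j=e^{-s_j}(1+O(\eps_j))$. Since $\sum\eps_j<\infty$, the sequence $(T-t_j)^qu(0,t_j)$ converges to a number of modulus one, and $\ell_j^4/(T-t_j)$ converges to a positive limit. After multiplying $u$ by a constant phase, \eqref{rough} on each interval $[t_j,t_{j+1}]$ gives the stated profile. By Lemma \ref{GK}, the origin is the only blow-up point. \qed

\appendix
\section{The quartic coefficient at the endpoint}

We prove Lemma \ref{alg} (iii). Let $k=0$ and $B=\lambda I$. By equivariance, $\bar Y$ is radial, and we write
\[
V=1+\lambda|y|^2+v_2|y|^4+\cdots,\qquad\Psi=f_1|y|^2+f_2|y|^4+f_3|y|^6+\cdots .
\]
We have $f_j=O(\lambda^{j+1})$. Since $k=0$, the coefficient of $|y|^{2j}$ in $V$ is $O(\lambda^{j+2})$ for $j\ge2$. Also $\lambda':=\frac1N\tr\bar\cF(\lambda I)=O(\lambda^3)$, so the term $\partial_B\bar Y_j\,\cF$ in \eqref{res} is negligible. Put
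\[
F_1=2N\beta+4\gamma,\qquad F_2=-N\beta-4\gamma,\qquad F_3=\tfrac23N\beta+4\gamma,\qquad H=2N\beta-8h .
\]
Using $\Delta|y|^{2j}=2j(2j+N-2)|y|^{2j-2}$ in \eqref{jets}, we obtain
\begin{align*}
\omega f_1&=DF_1\lambda^2+D\big(4(N+2)a_+F_2-8mDF_1\big)\lambda^3+O(\lambda^4),\\
2\omega f_2&=2DF_2\lambda^3+D\big(6(N+4)a_+F_3-8mD(2F_2-F_1)\big)\lambda^4+O(\lambda^5),\\
f_3&=DF_3\lambda^4+O(\lambda^5),\\
v_2&=6(N+4)\beta f_3+\big(4(N+2)\beta-16h\big)\lambda f_2+O(\lambda^5)=8D(\Gamma_N+4\gamma^2)\lambda^4+O(\lambda^5),\\
\omega\lambda'&=H\lambda f_1+4(N+2)\beta f_2+4(N+2)a_-v_2+4mf_1^2 .
\end{align*}
Direct expansion shows that
\[
HF_1+4(N+2)\beta F_2=-8\Gamma_N,\qquad HF_2+3(N+4)\beta F_3=32\gamma^2+4(3N+4)\beta\gamma .
\]
Now let $\Gamma_N=0$. The cubic term of $\lambda'$ vanishes, so the factors $\omega=1+O(\lambda)$ do not affect the quartic one. Thus
\[
\frac{c_*}D=4(N+2)a_+\big(32\gamma^2+4(3N+4)\beta\gamma\big)+128(N+2)a_-\gamma^2+4mDF_1\big(F_1+4(N+2)\beta\big).
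\]

By the proof of Lemma \ref{alg} (ii), we have $\beta=-\rho\gamma$ with $\rho=\rho_N$. Moreover $w:=1/(p-1-\rho)$ is positive, and $\delta^2=p(p-1+p\rho)w$. It follows that
\[
a_+=1-\rho-\rho(1+\rho)w,\qquad mD=(1+\rho)\big(1+(2+\rho)w\big).
\]
Using $a_++a_-=2$ and $N\rho=4/(3+\rho)$, we get
\begin{align*}
\frac{c_*}{16D\gamma^2}&=16(N+2)-(N+2)(3N+4)\rho\,a_++mD\,(2-N\rho)\big(2-(3N+4)\rho\big)\\
&=(N+2)\Big(16-\frac{4(3-2\rho^2-\rho^3)}{3+\rho}\Big)-\frac{4(1+\rho)^3(3+2\rho)}{(3+\rho)^2}+\frac{4(1+\rho)^2(2+\rho)}{3+\rho}\,w .
\end{align*}
Since $0<\rho\le1$, the first term is at least $36$, the second is at least $-10$, and the third is positive. Hence $c_*>0$. For $N=1$, the right-hand side equals $38+12/(p-2)$. \qed

\end{document}
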